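\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\usepackage[margin=1in]{geometry}

\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\I}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\cF}{\mathcal F}
\newcommand{\err}{\operatorname{err}}
\newcommand{\Ent}{\operatorname{Ent}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{\bf Subquadratic sample compression for classes of subquadratic dual VC dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A sample compression scheme recovers all the labels of a sample from a few of its examples. For a class of VC dimension $d$ and dual VC dimension $d^*$, the known general schemes have size $dd^*$ and $d^2$, up to logarithms. Both bounds are quadratic already when $d^*=d$. In this paper, we construct a scheme of size $O(d^{4/3}(d^*)^{1/3}\ln^{19}(2d))$. The exponent is $5/3$ when $d^*=O(d)$, and it is below $2$ whenever $d^*\le d^{2-\epsilon}$. The construction deletes examples from a large pool one at a time and reweights a distribution over concepts after each deletion. The weights keep selected label patterns exactly balanced and do not depend on the order of the deletions. As a result, the worst case discrepancy grows only with the square root of the number of examples on which a concept depends. We apply the result to symmetric relations, to translation invariant classes, and to long samples from arbitrary classes. The conjectured linear bound remains open.
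\end{abstract}

\section{Introduction}\label{sec:intro}

Sample compression schemes explain generalization by the number of examples needed to describe a predictor \citep{lw86}. Every class with a scheme of bounded size is learnable, and the sample compression conjecture asserts a sharp converse: every class of VC dimension $d$ has a scheme of size $O(d)$ \citep{fw95}. For structured families, such as maximum classes, the conjecture holds \citep{fw95}.

For general classes, progress has been slow. Boosting keeps $O(d\ln n)$ examples out of $n$ \citep{freund95}. \citet{my16} removed the dependence on $n$ and obtained size $O(dd^*\ln(2dd^*))$, where the dual VC dimension $d^*$ can be exponential in $d$. Recently, \citet{cai26} obtained size $O(d^2\ln^2(2d))$ for every class, and a bound of $O(d^2)$ is reported in \citet{proper26}. On a finite domain $\cX$, the size can be bounded by $d$ times a doubly logarithmic function of $|\cX|$ \citep{length26}.

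The two bounds that depend only on the dimensions meet at $d^2$ when $d^*=d$, which is the case for every symmetric relation. There is reason to ask whether the exponent $2$ is the truth. For the closely related recursive teaching dimension and for stable compression, linear bounds have just been refuted by quadratic lower bounds \citep{benevides26}. To our knowledge, no bound with an exponent below $2$ was known for ordinary compression, even for classes with $d^*=d$.

In this paper, we prove such a bound. We construct a scheme of size
\[
O\bigl(d^{4/3}(d^*)^{1/3}\ln^{19}(2d)\bigr).
\]
This improves on both $dd^*$ and $d^2$ by a power of $d$ throughout the range $d^{1/2+\epsilon}\le d^*\le d^{2-\epsilon}$. It gives no improvement when $d^*\geq d^2$, and it does not settle the linear conjecture.

We work in the framework of \citet{cai26}. From them we take the use of cell representatives, their decoding by multiplicative weights, and the entropy of the cells as a measure of progress. Each of their rounds spends about $d$ examples to gain a constant amount of entropy. Each of ours spends about $d\sqrt k$ examples to gain entropy about $k$, for some large $k$. Three ingredients make this possible. First, we choose a pool of examples for which the error of a concept fitted to a random subset is controlled by the information that the concept carries about the subset. Second, we show that a concept with information $k$ needs only about $k$ examples of its own. When $k$ is small, this lets us finish by the sparsification argument of \citet{my16}. Third, when $k$ is large, we shrink the pool by a sequential reweighting whose worst case discrepancy scales with $\sqrt k$. This last step is the main new one. Its updates are linear tilts in the sense of \citet{chen22}, and its analysis is a discrete relative of the bridge arguments used in stochastic localization \citep{eldan18}.

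Section~\ref{sec:review} reviews compression by representatives. Section~\ref{sec:method} develops the reweighting, and Section~\ref{sec:scheme} derives the scheme from it. We give applications in Section~\ref{sec:app} and conclude in Section~\ref{sec:concl}. All proofs are in the Appendix.

\section{Sample compression by representatives}\label{sec:review}

Let $\cC\subseteq\{0,1\}^{\cX}$ be a nonempty concept class. A realizable sample is a finite set $S\subseteq\cX$ labeled by some $c\in\cC$. A \emph{sample compression scheme} consists of two maps. The first sends each realizable sample to a labeled subset of it and a string of bits. The second sends this message to a function $\cX\to\{0,1\}$, which must agree with $c$ on all of $S$. The \emph{size} of the scheme is the largest number of examples plus bits in a message.

The dual class consists of the functions $h\mapsto h(x)$ on $\cC$, for $x\in\cX$. Throughout, $d\ge1$ and $d^*\ge1$ are integer upper bounds on the VC dimensions of $\cC$ and of its dual. By the Sauer--Shelah lemma \citep{sauer72}, the concepts produce at most $(n+1)^d$ label patterns on any $n$ points, and the points produce at most $(n+1)^{d^*}$ patterns on any $n$ concepts. We write $H$ for Shannon entropy in nats and $[M]$ for $\{1,\dots,M\}$.

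Fix a well-order of $\cC$. For finite $U\subseteq\cX$, let $r_U(h)$ be the first concept that agrees with $h$ on $U$, and let $R(U)=\{r_U(h):h\in\cC\}$ be the set of \emph{representatives}. A member of $R(U)$ is determined by its labels on $U$. Hence,
\begin{equation}\label{eq:reps}
|R(U)|\le(|U|+1)^d,\qquad R(U)\subseteq R(U')\quad\text{whenever }U\subseteq U'.
\end{equation}

Now fix a nonempty sample $S$ labeled by $c$. For a finitely supported distribution $\mu$ on $\cC$ and $h\sim\mu$, define
\[
\err(\mu)=\max_{x\in S}\Prb(h(x)\ne c(x)),\qquad \Ent(\mu,U)=H(h|_U)\le d\ln(|U|+1).
\]
The following reduction is due to \citet{cai26}. We include a short proof by the weighted majority algorithm of \citet{lw94}.

\begin{lemma}\label{lem:decode}
There is a reconstruction map, depending only on $\cC$, with the following property. If $U\subseteq S$ and some distribution $\nu$ on $R(U)$ has $\err(\nu)\le1/3$, then the labels of $S$ are reconstructed from a message of size $O(|U|+d\ln(|U|+2))$.
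\end{lemma}

It remains to find a small such $U$. We start from $U=\emptyset$ and the point mass at $c$, and we update the pair $(U,\mu)$ in rounds. Each round raises $\Ent(\mu,U)$, at the price of a few more points and a little more error. Since the entropy is bounded, the rounds must stop.

\section{Sequential reweighting}\label{sec:method}

In this section we construct one round, so $U\subseteq S$ and $\mu$ are fixed. Section~\ref{sec:pool} defines a pool of examples and the discrepancy that it causes. Section~\ref{sec:cores} identifies the examples on which a concept depends. Section~\ref{sec:weights} defines the weights used to shrink the pool, and Sections~\ref{sec:worst} and~\ref{sec:gain} bound their discrepancy and the entropy that they gain.

We assume $d^*\le d^2$ and set
\[
L=\lceil C_0\ln(2d)\rceil,\quad s=dL^{10},\quad M=2d^*Ls^2,\quad q=\frac sM,\quad b=\Bigl\lceil L^{17}(d^2/d^*)^{2/3}\Bigr\rceil.
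\]
Here $C_0$ is a sufficiently large absolute constant. We use freely that $L$ exceeds any absolute constant that appears, and that $(dL)^{40}\le e^L$. In particular, $4M+1\le e^L$. We have not tried to reduce the powers of $L$.

\subsection{Defining discrepancy}\label{sec:pool}

A \emph{pool} is a list $p_1,\dots,p_M$ of points of $S$, possibly with repetitions. For $B\subseteq[M]$, write $p(B)=\{p_u:u\in B\}$. Draw $h\sim\mu$ and, independently, a uniform $s$-element subset $V\subseteq[M]$. Put
\[
g=r_{U\cup p(V)}(h),\qquad f_x=\I[g(x)\ne h(x)],\qquad \iota=\ln\frac1{\Prb(g\mid h)}.
\]
Replacing $h$ by $g$ leaves the labels on $U$ unchanged. The mean of $f_x$ is the \emph{discrepancy} at $x$. It bounds the additional error at $x$ caused by the replacement. The variable $\iota$ is the information that $g$ carries about $V$. Since $g\in R(U\cup p([M]))$, the concept $g$ is determined by $h$ and its labels on the pool. Thus,
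\begin{equation}\label{eq:values}
\text{given $h$, the concept $g$ takes at most $(M+1)^d\le e^{dL}$ values.}
\end{equation}

Occam's razor suggests that $g$ differs from $h$ on at most an $\iota/s$ fraction of the pool. The next lemma gives a pool for which a corresponding bound holds at every point of the sample.

\begin{lemma}\label{lem:pool}
There is a pool such that $\E[f_x/(1+\iota)]\le36/s$ for every $x\in S$.
\end{lemma}

We fix this pool for the rest of the round.

\subsection{Cores}\label{sec:cores}

Most elements of $V$ can be exchanged for random ones without losing $g$ as a representative. We isolate the others by the spread approximation method \citep{alwz21,kz24}.

\begin{lemma}\label{lem:core}
We can assign a \emph{core} $A\subseteq V$ to some of the outcomes $(h,V)$, of total probability at least $1/2$, so that the following holds. For every outcome with a core, $|A|\le\iota+1$ and
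\[
\Prb_Q\bigl(g\in R(U\cup p(A\cup Q))\bigr)\ge1-e^{-L},
\]
where $Q$ is a uniform subset of $[M]$ of size $sL^3$.
\end{lemma}

One set $Q$ can therefore be shared by many concepts, each of which pays only for its core. By eq.~\eqref{eq:values}, $\Prb(\iota>2dL)\le e^{-L}$. So with probability at least $2/5$ there is a core and $\iota\le2dL$. Splitting the range $(b,2dL]$ into at most $L$ dyadic intervals, we find that at least one of the following holds:
\begin{align}
&\Prb(\text{there is a core and }\iota\le\min\{b,2dL\})\ge1/5,\label{eq:low}\\
&\Prb(\text{there is a core and }k<\iota\le2k)\ge L^{-2}\quad\text{for some integer }k\in[b,2dL].\label{eq:high}
\end{align}
Under \eqref{eq:low} the cores are small, and we will finish in Section~\ref{sec:scheme}. For the rest of this section we assume \eqref{eq:high} and set
\[
a=3k,\qquad\beta=\frac k{L^8},\qquad\delta=\frac ks,\qquad\kappa=\frac{\delta}{16L^2\sqrt a},\qquad m_0=3sL^8.
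\]
Note that $\beta\ge1$, that $a\le s\le m_0<M$, and that $a^2/m\le as/m\le\beta$ for all $m\ge m_0$.

Call the outcomes in \eqref{eq:high} \emph{active}. On all other outcomes, redefine $g=h$ and $A=\emptyset$. Let $\omega$ record $h$, $g$, $A$ and whether the outcome is active, and let $\pi_0$ be its law. For any distribution $\pi$ of $\omega$, write $\pi(f)$ for the mean of $f$, and define the \emph{worst case discrepancy}
\[
\Delta(\pi)=\max_{x\in S}\pi(f_x).
\]
Lemmas~\ref{lem:pool} and~\ref{lem:core} and the inclusion $A\subseteq V$ give, for all $h$, $g$ and $T\subseteq[M]$,
\begin{equation}\label{eq:start}
\Delta(\pi_0)\le108\delta,\qquad|A|\le a,\qquad\pi_0(T\subseteq A\mid h)\le q^{|T|},\qquad\pi_0(\text{active},g\mid h)\le e^{-k}.
\end{equation}

\subsection{Shrinking the pool while preserving balance}\label{sec:weights}

Under $\pi_0$, the labels of $g$ on the pool have large entropy, but the pool is too large to keep. We would like to retain a random part $B$ of it and move the weight to outcomes whose cores lie in $B$. Simply conditioning on $A\subseteq B$ may create a large discrepancy. For example, a point $x$ may detect a single element of the core, and this point may be chosen after seeing $B$. We therefore hold fixed the joint law of all the labels that have substantial entropy, and we allow a few elements of each core to stay outside $B$.

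We define a distribution $\pi_B$ for every $B\subseteq[M]$ with $|B|\ge m_0$, by downward induction from $\pi_{[M]}=\pi_0$. Suppose that $\pi_B$ is defined and that $m=|B|>m_0$. All probabilities and entropies in the next two paragraphs refer to $\pi_B$.

We first choose the labels to balance. Start with $W=\emptyset$. As long as $H(g|_W\mid h)<\beta$ and some $x\in S$ has $H(g(x)\mid h,g|_W)>\kappa$, add such an $x$ to $W$. The resulting set $W_B$ has at most $\beta/\kappa+1$ points. Call $B$ \emph{rich} if $H(g|_{W_B}\mid h)\ge\beta$, and \emph{poor} otherwise. For poor $B$, the \emph{cell} $z=(h,g|_{W_B})$ satisfies
\begin{equation}\label{eq:poor}
H(z\mid h)<\beta,\qquad H(f_x\mid z)\le\kappa\quad\text{for all }x\in S.
\end{equation}

We next define the effect of deleting an index $u\in B$. If $B$ is rich, put $\eta_u=0$. If $B$ is poor, let $w_z(u)=\pi_B(u\in A\mid z)$. List $B$ in decreasing order of $w_z$, and let $J_z$ be the shortest initial segment for which $\sum_{u\in B\setminus J_z}w_z(u)^2\le16\beta$. These are the indices that the cell reveals, and we exempt them from the reweighting. Put
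\[
\xi_u=\I[u\notin J_z]\bigl(w_z(u)-\I[u\in A]\bigr),\qquad\bar\xi=\frac1m\sum_{u\in B}\xi_u,\qquad\eta_u=\frac{\xi_u-\bar\xi}{1+a/m}.
\]
Both $\sum_uw_z(u)$ and $|A|$ are at most $a$. Hence $|\bar\xi|\le a/m$ and $\sum_u\xi_u^2\le\sum_u|\xi_u|\le2a$. It follows that
\begin{equation}\label{eq:eta}
|\eta_u|\le1,\qquad\sum_{u\in B}\eta_u=0,\qquad\sum_{u\in B}\eta_u^2\le2a,\qquad\pi_B(\eta_u\mid z)=0.
\end{equation}

Finally, define
\begin{equation}\label{eq:update}
\pi_{B,u}(\omega)=\pi_B(\omega)\bigl(1+\eta_u(\omega)\bigr),\qquad\pi_{P}=\frac1{M-|P|}\sum_{u\notin P}\pi_{P\cup\{u\},u}\quad\text{for }|P|=m-1.
\end{equation}
By eq.~\eqref{eq:eta}, these are probability distributions, supported within the support of $\pi_0$, under which $h\sim\mu$. Moreover, the average of $\pi_B$ over all $B$ of a given size is $\pi_0$. The second formula in eq.~\eqref{eq:update} averages over the index deleted last. Consequently, $\pi_P$ depends only on $P$ and not on the order of the deletions.

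\subsection{Worst case discrepancy}\label{sec:worst}

The change from $\pi_0$ to $\pi_P$ is a sum of one term for each deletion. Because the order has been forgotten, each term is an average over all the indices that remain to be deleted.

\begin{theorem}\label{thm:disc}
Let $m_0\le j\le M$ and $|P|=j$. For $m>j$, let $B_m$ be a uniform superset of $P$ of size $m$, and let $\eta_u$ be the functions defined for $B_m$. Then, for every function $f$ of $\omega$,
\begin{equation}\label{eq:tele}
\pi_P(f)-\pi_0(f)=\sum_{m=j+1}^M\E_{B_m}\bigl[\pi_{B_m}(fZ_m)\bigr],\qquad Z_m=\frac1{m-j}\sum_{u\in B_m\setminus P}\eta_u.
\end{equation}
If $P$ is a uniform $j$-element set, then $\Delta(\pi_P)\le110\delta$ with probability at least $1-2e^{-2L}$.
\end{theorem}

The bound comes from two facts. Since the cells are balanced, only the part of $f_x$ that the cell does not predict contributes, and its mean absolute value is at most $\kappa$. Since $Z_m$ averages a centered vector over a random set, it is at most about $\sqrt a/(m-j)$. The factor $Z_m$ does not involve $x$, so no union bound over the sample is needed. The sum is then about $\kappa\sqrt a$.

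\subsection{Gaining entropy while controlling discrepancy}\label{sec:gain}

A rich set with small discrepancy gives entropy $\beta$ at once, on about $\beta/\kappa$ points. If there is no such set, almost every deletion is a reweighting step, and the cores move into the remaining pool.

\begin{lemma}\label{lem:outside}
Suppose that every rich set $B$ has $\Delta(\pi_B)>110\delta$. Then a uniform $m_0$-element set $P$ satisfies $\E_P\,\pi_P(|A\setminus P|)\le\beta L^3$.
\end{lemma}

In that case $g$ is nearly determined by its labels on $p(P\cup Q)$, while it still has large entropy under $\pi_P$. Either way, we obtain a round.

\begin{theorem}\label{thm:round}
Under \eqref{eq:high}, there are $U'$ with $U\subseteq U'\subseteq S$ and a finitely supported $\mu'$ such that
\[
|U'|\le|U|+s\sqrt k,\qquad\err(\mu')\le\err(\mu)+\frac{110k}s,\qquad\Ent(\mu',U')\ge\Ent(\mu,U)+\frac k{L^8}.
\]
\end{theorem}

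\section{The compression scheme}\label{sec:scheme}

We apply Theorem~\ref{thm:round} until \eqref{eq:low} holds. Ignoring logarithms, the values of $k$ sum to at most $d$ and each is at least $b$, so the rounds use $d^2/\sqrt b$ points. We then draw about $d^*$ concepts with small cores, as in \citet{my16}, and keep their cores together with one common set $Q$. This uses about $d^*b+d$ points. Our choice of $b$ balances the two costs.

\begin{theorem}\label{thm:main}
Let $1\le d^*\le d^2$. Every class of VC dimension at most $d$ and dual VC dimension at most $d^*$ has a sample compression scheme of size
\[
O\bigl(d^{4/3}(d^*)^{1/3}\ln^{19}(2d)\bigr).
\]
The reconstruction map does not depend on $d^*$, and the bound holds for a given sample $S$ as soon as the restriction of the class to $S$ has dual VC dimension at most $d^*$.
\end{theorem}

For $d^*>d^2$, the same bound follows from the theorem of \citet{cai26}. It is therefore valid for all classes.

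\section{Applications}\label{sec:app}

\subsection{Symmetric relations and translates}

Let $\cC$ be the family of neighborhoods of a symmetric relation on $\cX$, such as a graph or the relation of being within a fixed distance in a metric space. Then $\cC$ and its dual have the same VC dimension $d$. The same is true for the translates of a set $E$ in an abelian group, since the dual class consists of the translates of $-E$. In both cases the earlier general bounds are at least quadratic, whereas Theorem~\ref{thm:main} gives size $O(d^{5/3}\ln^{19}(2d))$.

\subsection{Long samples from arbitrary classes}

On $n\geq2$ points, every class has dual VC dimension at most $\log_2n$. Thus every class of VC dimension $d$ compresses samples of size $n\le2^{d^2}$ to size
\[
O\bigl(d^{4/3}(\ln n)^{1/3}\ln^{19}(2d)\bigr),
\]
regardless of the size of the domain. This is smaller than both $d\ln n$ and $d^2$ by a power of $d$ when $d^{1/2+\epsilon}\le\ln n\le d^{2-\epsilon}$. In particular, a quadratic lower bound for sample compression would require samples of size at least $\exp(d^{2-o(1)})$, and classes of dual VC dimension at least $d^{2-o(1)}$.

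\section{Conclusions}\label{sec:concl}

We have shown that quadratic size is not necessary for sample compression when the dual VC dimension is at most $d^{2-\epsilon}$. The saving comes from reweighting a distribution over concepts so that its informative labels stay balanced while the pool that supports it shrinks.

Two limitations suggest further work. The first is the factor $\sqrt k$ in Theorem~\ref{thm:round}. Removing it would give size $d\sqrt{d^*}$ up to logarithms. The second is the last step, which is the only place where $d^*$ enters the number of retained points other than through a logarithm. A different way to finish from concepts with small cores could lead to a subquadratic bound for every VC class.

\section*{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:decode}]
Given a list of labeled examples, give each member of $R(U)$ the weight $2^{-i}$, where $i$ is its number of mistakes on the list. Predict by weighted majority, breaking ties toward $0$. The compressor starts with the empty list and appends a misclassified example of $S$ as long as one exists. Each such step multiplies the total weight by at most $3/4$. Since $\err(\nu)\le1/3$, after $t$ steps some member of $R(U)$ has made at most $t/3$ mistakes. Hence $2^{-t/3}\le|R(U)|(3/4)^t$, and $t\le18d\ln(|U|+1)$.

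The message consists of the examples in $U$ or in the list. For each of them, in a fixed order of $\cX$, it includes one bit for membership in $U$ and, in unary, its multiplicity in the list. This determines the final vote, which is correct on $S$.
\end{proof}

We will use the following form of the standard symmetrization argument.

\begin{lemma}\label{lem:sym}
Let $\Phi$ be a finite family of $[0,1]$-valued functions that produces at most $\Pi$ vectors of values on any $2n$ arguments. Let $\hat\varphi$ be the average of $\varphi$ over $n$ independent, identically distributed arguments. Then both $\E\max_\varphi(\hat\varphi-3\E\varphi)$ and $\E\max_\varphi(\E\varphi-3\hat\varphi)$ are at most $2\ln\Pi/n$.
\end{lemma}

\begin{proof}
Take two independent samples $(v_l)$ and $(v_l')$. By Jensen's inequality, both quantities are at most $n^{-1}\E\max_\varphi\sum_l(\varphi(v_l)-3\varphi(v'_l))$. Swap $v_l$ and $v'_l$ independently with probability $1/2$, which does not change this expectation, and condition on the samples. For $y,y'\in[0,1]$,
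\[
\tfrac12\bigl(e^{(y-3y')/2}+e^{(y'-3y)/2}\bigr)\le1,
\]
because the left side is convex and the inequality holds at the four corners. So each of the at most $\Pi$ distinct sums $\Sigma$ has $\E e^{\Sigma/2}\le1$ over the swaps. Their expected maximum is therefore at most $2\ln\Pi$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pool}]
For a distribution $D$ on $S$, put
\[
\varepsilon(h,g)=D\{x:g(x)\ne h(x)\},\qquad\varphi_x(h,g)=\frac{\I[g(x)\ne h(x)]}{1+s\,\varepsilon(h,g)}.
\]
Let $F_x(D)$ be the mean of $\varphi_x$ when $h\sim\mu$ and $g=r_{U\cup\{v_1,\dots,v_s\}}(h)$, with $v_1,\dots,v_s$ drawn independently from $D$. This is continuous in $D$, and
\[
\bar F(D):=\sum_xD(x)F_x(D)=\E\Bigl[\frac{\varepsilon}{1+s\varepsilon}\Bigr]\le\frac1s.
\]
Following \citet{nash51}, let $\gamma_x=\max\{F_x-\bar F,0\}$ and apply Brouwer's theorem to the map $D\mapsto(D+\gamma)/(1+\sum_x\gamma_x)$. At a fixed point, $\gamma_x=D(x)\sum_{x'}\gamma_{x'}$ for all $x$. Some $x$ in the support of $D$ has $\gamma_x=0$, so $\gamma=0$. We fix this $D$, for which $F_x(D)\le1/s$ for all $x\in S$.

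Draw the pool independently from $D$. Let $\hat\varepsilon(h,g)$ be the fraction of its entries on which $h$ and $g$ differ. Define
\[
Y_1=\max_{x\in S}\E_{h,V}\,\varphi_x(h,g),\qquad Y_2=\max_{h,g\in\cC}\bigl(\varepsilon(h,g)-3\hat\varepsilon(h,g)\bigr).
\]
Both are nonnegative functions of the pool.

To bound $Y_1$, partition $[M]$ uniformly into $N=M/s=2d^*Ls$ blocks $V_l$ of size $s$. Draw independent $h_l\sim\mu$, and let $g_l=r_{U\cup p(V_l)}(h_l)$. Given the pool, $N^{-1}\sum_l\varphi_x(h_l,g_l)$ has mean $\E_{h,V}\,\varphi_x$. Unconditionally, the pairs $(h_l,g_l)$ are independent and identically distributed, and $\varphi_x$ has mean $F_x(D)$. On $2N$ pairs, the functions $\varphi_x$ produce at most $(4N+1)^{d^*}$ vectors. Jensen's inequality and Lemma~\ref{lem:sym} give $\E Y_1\le3/s+2d^*L/N=4/s$.

Lemma~\ref{lem:sym} with $\Pi=(2M+1)^{2d}$ also gives $\E Y_2\le4dL/M\le1/(3s)$. By Markov's inequality, some pool has $Y_1\le12/s$ and $Y_2\le1/s$. Fix it. A concept $g$ can arise from $h$ only if $V$ avoids all the entries on which they differ. So $\Prb(g\mid h)\le e^{-s\hat\varepsilon(h,g)}$, that is, $s\hat\varepsilon\le\iota$. Therefore $1+s\varepsilon\le2+3\iota\le3(1+\iota)$, and $\E[f_x/(1+\iota)]\le3Y_1\le36/s$.
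\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:core}]
We use the spread lemma \citep{alwz21,fknp21} in the following form. There is an absolute constant $C_1$ with this property. Suppose that a distribution on subsets of $[M]$ of size at most $s$, where $s\ge2$, contains each fixed set $T$ with probability at most $\rho^{|T|}$. Include each index in a random set independently with probability $\min\{1,C_1\rho\ln s\}$. Then this set contains a member of the support with probability at least $1/2$.

Fix $h$ and a possible value $g$. Let $\cF$ initially be the family of sets $V$ that produce $g$. It is an $e^{-\iota}$ fraction of all $s$-element sets. As long as $\cF$ retains more than half of its original members, choose an inclusion-maximal set $A$ such that
\[
|\{V\in\cF:A\subseteq V\}|\ge(eq)^{|A|}|\cF|.
\]
The empty set satisfies this inequality, so $A$ exists. Assign the core $A$ to all the sets counted on the left, and remove them from $\cF$. In the end, at least half of the original members have a core.

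At most a $q^{|A|}$ fraction of all $s$-element sets contain $A$. Hence $q^{|A|}\ge(eq)^{|A|}e^{-\iota}/2$, and $|A|\le\iota+1$.

Let $V$ be uniform among the sets that received $A$ in one step. By maximality, $V\setminus A$ satisfies the hypothesis of the spread lemma with $\rho=eq$. The union of $3L$ independent random sets from that lemma contains some such $V\setminus A$, except with probability $2^{-3L}$. The size of this union is binomial with mean at most $3eC_1sL^2\le sL^3/6$. By the Chernoff bound, it exceeds $sL^3$ with probability at most $2^{-sL^3}$. Padding the union with random indices, we see that $Q$ contains some such $V\setminus A$ with probability at least $1-e^{-L}$. In that case $g\in R(U\cup p(V))\subseteq R(U\cup p(A\cup Q))$ by eq.~\eqref{eq:reps}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:disc}]
Realize the sets $B_m$ as a chain. Start from $B_j=P$, and obtain $B_m$ by adding a uniform index $u_m\notin B_{m-1}$. By eq.~\eqref{eq:update}, the mean of $\pi_{B_m,u_m}$ given $B_{m-1}$ is $\pi_{B_{m-1}}$. Therefore
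\[
\E\bigl[\pi_{B_{m-1}}(f)-\pi_{B_m}(f)\bigr]=\E\bigl[\pi_{B_m}(f\eta_{u_m})\bigr].
\]
Given $B_m$, the index $u_m$ is uniform on $B_m\setminus P$, so we may replace $\eta_{u_m}$ by $Z_m$. Summing over $m$ proves eq.~\eqref{eq:tele}.

Put $t_m=8L\sqrt a/(m-j)$. If $B=B_m$ is rich, then $Z_m=0$. If it is poor, let $\bar f_x=\pi_B(f_x\mid z)$. The entropy of a bit with mean $y$ is at least $2y(1-y)$, so eq.~\eqref{eq:poor} gives $\pi_B(|f_x-\bar f_x|)\le\kappa$. By eq.~\eqref{eq:eta}, $|Z_m|\le1$ and $\pi_B(Z_m\mid z)=0$. Thus, for every $x\in S$,
\[
\pi_B(f_xZ_m)=\pi_B\bigl((f_x-\bar f_x)Z_m\bigr)\le\kappa t_m+\pi_B(|Z_m|>t_m).
\]
Since $\sum_m\kappa t_m\le8\kappa L\sqrt a\,(1+\ln M)\le\delta$, eqs.~\eqref{eq:start} and~\eqref{eq:tele} yield
\[
\Delta(\pi_P)\le109\delta+\tau(P),\qquad\tau(P)=\sum_{m>j}\E_{B_m}\pi_{B_m}(|Z_m|>t_m).
\]

Now let $P$ be uniform. Given $B_m$, the set $B_m\setminus P$ is a uniform subset of $B_m$ of size $m-j$. The vector $(\eta_u(\omega))_u$ depends only on $B_m$ and $\omega$. Bernstein's inequality applies to sampling without replacement, by Theorem~4 of \citet{hoeffding63}. By eq.~\eqref{eq:eta}, the summands are centered and bounded by $1$, and their variances sum to at most $2a$. Hence, for each fixed $B_m$ and $\omega$,
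\[
\Bigl|\sum_{u\in B_m\setminus P}\eta_u(\omega)\Bigr|\le\sqrt{2\cdot2a\cdot4L}+4L\le8L\sqrt a
\]
except with probability $2e^{-4L}$. So $\E\tau(P)\le2Me^{-4L}$. As $\delta\ge1/s$, Markov's inequality gives $\Prb(\tau(P)>\delta)\le2Mse^{-4L}\le2e^{-2L}$.
\end{proof}

The two remaining results of Section~\ref{sec:method} rest on a bound for the overlap of two cores. For outcomes $\omega$ and $\omega'$, let $X=|A\cap A'|$. Let $\chi(\omega,\omega')$ be either the constant $1$ or the indicator that both outcomes are active and $g=g'$. For $\theta\ge1$, define
\[
G^\chi_m(\theta)=\E\bigl[\chi(\omega,\omega')\,\theta^X\bigr].
\]
Here $B$ is a uniform $m$-element set, $h\sim\mu$, and $\omega,\omega'$ are drawn independently from $\pi_B(\cdot\mid h)$.

\begin{lemma}\label{lem:overlap}
For $m_0\le m\le M$ and $\theta\ge1$, we have $G^\chi_m(\theta)\le e^{17\beta L}\,G^\chi_M(\theta M/m)$.
\end{lemma}

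\begin{proof}
The expansion
\begin{equation}\label{eq:expand}
\theta^X=\sum_{T\subseteq[M]}(\theta-1)^{|T|}\,\I[T\subseteq A]\,\I[T\subseteq A']
\end{equation}
shows that $\chi\theta^X$ is a positive semidefinite kernel, so its quadratic form is convex. All the distributions in eq.~\eqref{eq:update} give $h$ the same law. Thus the averaging in that equation can only decrease the form, and for $m>m_0$,
\[
G^\chi_{m-1}(\theta)\le\E\Bigl[\chi\,\theta^X\,\frac1m\sum_{u\in B}(1+\eta_u)(1+\eta'_u)\Bigr]=\E\Bigl[\chi\,\theta^X\Bigl(1+\frac1m\sum_{u\in B}\eta_u\eta'_u\Bigr)\Bigr].
\]
Here $|B|=m$, and primes refer to $\omega'$.

For poor $B$, we drop the nonpositive cross terms and apply the Cauchy--Schwarz inequality and the definition of $J_z$:
\[
\sum_u\xi_u\xi'_u\le X+\sum_{u\in B\setminus(J_z\cup J_{z'})}w_z(u)w_{z'}(u)\le X+16\beta.
\]
Centering adds $-m\bar\xi\bar\xi'\le a^2/m\le\beta$. So $\sum_u\eta_u\eta'_u\le X+17\beta$, which also holds for rich $B$. Since $1+(X+17\beta)/m\le(1+1/m)^Xe^{17\beta/m}$, we obtain
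\[
G^\chi_{m-1}(\theta)\le e^{17\beta/m}\,G^\chi_m\bigl(\theta(1+1/m)\bigr).
\]
Iterate, using $\sum_{l=m+1}^M1/l\le L$ and $\prod_{l=m+1}^M(1+1/l)\le M/m$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:outside}]
We first bound the overlaps, then the weight of the exempt indices, and then the number of core elements that leave the pool.

\emph{Overlaps.} Fix $m>m_0$ and let $B$ be a uniform $m$-element set. Put
\[
G_{B,h}(\theta)=\sum_T(\theta-1)^{|T|}\pi_B(T\subseteq A\mid h)^2.
\]
By eq.~\eqref{eq:expand}, its mean is $G^1_m(\theta)$. Eq.~\eqref{eq:start} gives $G^1_M(\theta)\le(1+\theta q)^a\le e^{\theta as/M}$. Lemma~\ref{lem:overlap} then gives $G^1_m(\theta)\le e^{17\beta L+\theta\beta}$. Define
\[
\Gamma=\Gamma_{B,h}=\ln\Bigl(1+\sum_{\theta=2}^\infty e^{-2\theta\beta}G_{B,h}(\theta)\Bigr)\ge0.
\]
As $\beta\ge1$, we have $\E e^\Gamma\le2e^{17\beta L}$, so $\E\Gamma\le17\beta L+1$. Also, $\ln G_{B,h}(\theta)\le\Gamma+2\theta\beta$ for all integers $\theta\ge2$.

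\emph{Exempt indices.} Let $B$ be poor and let $z$ be a cell of positive probability. Write $w=w_z$, and put
\[
I=\Gamma+\ln\frac1{\pi_B(z\mid h)},\qquad t=\lfloor I/\beta\rfloor+1,\qquad y_u=\min\{1,t\,w(u)\}\quad(u\in B).
\]
Let $\Psi=\prod_{u\in A\cap B}(1+y_u)$. Expanding the product and applying the Cauchy--Schwarz inequality,
\[
\pi_B(\Psi\mid h)=\sum_{T\subseteq B}\pi_B(T\subseteq A\mid h)\prod_{u\in T}y_u\le G_{B,h}(2t+1)^{1/2}\exp\Bigl(\sum_u\frac{y_u^2}{4t}\Bigr).
\]
We have $\ln(1+y_u)\ge y_u/2$ and $y_u^2\le t\,w(u)y_u$. So Jensen's inequality gives
\[
\frac12\sum_uw(u)y_u\le\pi_B(\ln\Psi\mid z)\le\ln\frac{\pi_B(\Psi\mid h)}{\pi_B(z\mid h)}\le I+3t\beta+\frac14\sum_uw(u)y_u.
\]
Hence $\sum_uw(u)y_u\le4I+12t\beta$. The indices with $w(u)\le1/t$ therefore have $\sum w(u)^2\le4I/t+12\beta\le16\beta$. It follows that $J_z$ contains only indices with $y_u=1$, and
\begin{equation}\label{eq:exempt}
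\sum_{u\in J_z}w_z(u)\le4I+12t\beta\le16I+12\beta.
\end{equation}
Averaging over $B$ and $z$, eq.~\eqref{eq:poor} gives $\E[I\cdot\I[B\text{ poor}]]\le17\beta L+1+\beta\le18\beta L$.

\emph{Elements outside the pool.} Let $o_m=\E_B\,\pi_B(|A\setminus B|)$, so that $o_M=0$. By eq.~\eqref{eq:update} and $\sum_u\eta_u=0$,
\[
o_{m-1}-o_m=\frac1m\,\E_B\,\pi_B\Bigl(\sum_{u\in A\cap B}(1+\eta_u)\Bigr).
\]
Suppose that $B$ is poor and $u\in A\cap B$. If $u\in J_z$, then $1+\eta_u\le2$. Otherwise,
\[
1+\eta_u=\frac{w_z(u)+a/m-\bar\xi}{1+a/m}\le w_z(u)+\frac{2a}m.
\]
By eq.~\eqref{eq:exempt}, the mean of the sum given $z$ is at most
\[
2(16I+12\beta)+16\beta+2a^2/m\le32I+42\beta.
\]
If $B$ is rich, the sum is at most $a$. By the hypothesis and Theorem~\ref{thm:disc}, $B$ is rich with probability at most $2e^{-2L}$. Altogether,
\[
o_{m-1}-o_m\le\frac{576\beta L+42\beta+2ae^{-2L}}m\le\frac{600\beta L}m.
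\]
Summing over $m$ gives $o_{m_0}\le600\beta L^2\le\beta L^3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
It suffices to find $B$ and $W\subseteq S$ such that
\begin{equation}\label{eq:goal}
\Delta(\pi_B)\le110\delta,\qquad|W|\le s\sqrt k,\qquad H(g|_W\mid h)\ge\beta\ \text{ under }\pi_B.
\end{equation}
Indeed, let $U'=U\cup W$ and let $\mu'$ be the law of $g$ under $\pi_B$. Since $h\sim\mu$, we have $\err(\mu')\le\err(\mu)+110\delta$. Since $g|_U=h|_U$ is a function of $h$,
\[
H(g|_{U'})=H(h|_U)+H(g|_W\mid h|_U)\ge\Ent(\mu,U)+\beta.
\]

If some rich $B$ has $\Delta(\pi_B)\le110\delta$, take $W=W_B$. Its size is at most $\beta/\kappa+1=16s\sqrt{3k}/L^6+1\le s\sqrt k$.

Otherwise, Lemma~\ref{lem:outside} applies. Let $P$ and $Q$ be independent uniform subsets of $[M]$ of sizes $m_0$ and $sL^3$, and put $W=p(P\cup Q)$. Then $|W|\le4sL^8\le s\sqrt k$, because $k\ge b\ge L^{17}$. We show that \eqref{eq:goal} holds for $B=P$ with positive probability.

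\emph{The concept retains its entropy.} Let $\chi$ be the indicator that both outcomes are active and $g=g'$. By eq.~\eqref{eq:expand}, and bounding one factor in each square by eq.~\eqref{eq:start},
\begin{align*}
G^\chi_M(M/m_0)&\le\E_h\sum_{g,T}\Bigl(\frac M{m_0}\Bigr)^{|T|}\pi_0(\text{active},g,T\subseteq A\mid h)^2\\
&\le\sum_{l=0}^a\binom al\Bigl(\frac M{m_0}\Bigr)^l\min\{e^{-k},q^l\}.
\end{align*}
A term with $l\le k/(2L)$ is at most $M^le^{-k}\le e^{-k/2}$. A term with $l>k/(2L)$ is at most $(eas/(lm_0))^l\le(2e/L^7)^l\le e^{-k/(2L)}$. Since $a+1\le e^{\beta L}$, Lemma~\ref{lem:overlap} gives
\[
G^\chi_{m_0}(1)\le e^{18\beta L-k/(2L)}\le e^{-k/(3L)}.
\]
Draw $P$ and then $\omega\sim\pi_P$. The outcome has law $\pi_0$, so it is active with probability at least $L^{-2}$. Moreover,
\[
G^\chi_{m_0}(1)=\E\bigl[\I[\text{active}]\,\pi_P(\text{active},g\mid h)\bigr].
\]
By Markov's inequality, the probability that the outcome is active and $\pi_P(\text{active},g\mid h)>e^{-k/(6L)}$ is at most $e^{-k/(6L)}\le L^{-2}/2$. Let $Y$ record $g$ and whether the outcome is active, and write $H_P$ for entropy under $\pi_P$. We conclude that
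\[
\E_P\,H_P(Y\mid h)\ge\frac1{2L^2}\cdot\frac k{6L}=\frac{\beta L^5}{12}.
\]

\emph{The entropy is visible on $W$.} Say that an outcome \emph{fails} if it is active and $g\notin R(U\cup p(A\cup Q))$. By Lemma~\ref{lem:core}, each outcome fails with probability at most $e^{-L}$ over $Q$. Given $P$, $Q$ and $h$, we can recover $Y$ from four items:
\begin{enumerate}
\item the labels $g|_W$;
\item whether the outcome is active and whether it fails;
\item the set $A\setminus P$, with the labels of $g$ at the corresponding points;
\item in case of failure, $g$ itself.
\end{enumerate}
Indeed, an inactive outcome has $g=h$. An active outcome that does not fail has $g\in R(U\cup W\cup p(A\setminus P))$ by eq.~\eqref{eq:reps}, so its labels on that set determine it.

The second item has entropy at most $2$. The third has entropy at most $\ln(a+1)+\ln(2M)\,\pi_P(|A\setminus P|)$. By eq.~\eqref{eq:values}, the fourth contributes at most $dL$ times the probability of failure. Using Lemma~\ref{lem:outside},
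\[
\E_{P,Q}\,H_P(g|_W\mid h)\ge\frac{\beta L^5}{12}-2-L-\beta L^4-dLe^{-L}\ge2\beta.
\]
The entropy on the left never exceeds $dL$. It is therefore at least $\beta$ with probability at least $\beta/(dL)\ge e^{-L}$. By Theorem~\ref{thm:disc}, $\Delta(\pi_P)>110\delta$ has probability at most $2e^{-2L}<e^{-L}$. So some $P$ and $Q$ satisfy \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Start with $U=\emptyset$ and $\mu$ the point mass at $c$. In each round, construct the pool and the cores. Stop if \eqref{eq:low} holds, and otherwise apply Theorem~\ref{thm:round}. Let $K$ be the sum of the values of $k$ used so far. Each of them is at least $b$, so
\[
|U|\le\frac{sK}{\sqrt b},\qquad\err(\mu)\le\frac{110K}s,\qquad\Ent(\mu,U)\ge\frac K{L^8}.
\]
We claim that $K\le dL^9$ after every round. If this holds before a round, then after it $K\le dL^9+2dL$, so $|U|+1\le e^L$. Then $K/L^8\le\Ent(\mu,U)\le dL$, which proves the claim. The process therefore stops, with
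\[
|U|\le\frac{d^2L^{19}}{\sqrt b},\qquad\err(\mu)\le\frac{110}L.
\]

In the last round, condition on the event in \eqref{eq:low}. By Lemma~\ref{lem:pool}, for every $x\in S$ the conditional probability that $g(x)\ne c(x)$ is at most
\[
5\Bigl(\frac{110}L+\frac{36(1+2dL)}s\Bigr)\le\frac{555}L.
\]
Draw $n=d^*L^2$ independent outcomes from this conditional law, with concepts $g_l$ and cores $A_l$. Let $\nu$ be the empirical distribution of the $g_l$. Apply Lemma~\ref{lem:sym} to the functions $g\mapsto\I[g(x)\ne c(x)]$, $x\in S$, with $\Pi=(2n+1)^{d^*}$. This gives $\E\err(\nu)\le1667/L\le1/3$. Fix outcomes for which $\err(\nu)\le1/3$.

Since $ne^{-L}<1$, Lemma~\ref{lem:core} provides one set $Q$ that works for all $n$ outcomes. Then $\nu$ is supported on $R(U^+)$, where $U^+=U\cup p(Q\cup A_1\cup\dots\cup A_n)$, and
\[
|U^+|\le\frac{d^2L^{19}}{\sqrt b}+dL^{13}+d^*L^2(b+1)=O\bigl(d^{4/3}(d^*)^{1/3}L^{19}\bigr).
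\]
Lemma~\ref{lem:decode} gives a message of the stated size, and its reconstruction map does not depend on $d^*$. The dual dimension was used only in Lemma~\ref{lem:pool} and in the choice of $\nu$, both times to count patterns produced by points of $S$. This proves the last assertion.
\end{proof}

\end{document}
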